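\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{main-theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\title[Kato-class potentials with infinitely many gaps]{Periodic Kato-class potentials with \\ infinitely many spectral gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

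\begin{document}

\begin{abstract}
The Bethe--Sommerfeld conjecture states that a periodic Schr\"odinger operator in two or more dimensions has finitely many spectral gaps. It is known to hold for smooth potentials. This paper shows that it fails in the Kato class: in every dimension $d\geq10$ and for every irrational lattice, a Baire generic periodic potential of that class has infinitely many gaps. Moreover, a gap can be opened at any sufficiently high energy by a perturbation of small Kato norm. The perturbation is a dilute random array of resonators, each carrying a compactly supported eigenfunction. The resulting flat bands are then coupled to the other Bloch waves so as to remove the whole Fermi surface.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about the number of gaps in the spectrum of $H_V=-\Delta+V$ in $L^2(\R^d)$. The potential $V$ is real, periodic with respect to a lattice $\Gamma$, and belongs to the \emph{Kato class}:
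\begin{equation}\label{id:Kato}
\lim_{r\to0}\,\sup_{x}\int_{|x-y|<r}\frac{|V(y)|}{|x-y|^{d-2}}\,\dd y=0.
\end{equation}
Let $\|V\|_\K$ be the supremum in \eqref{id:Kato} for $r=1$. For a compactly supported function, let $\|\cdot\|_*$ be the supremum for $r=\infty$. The periodic Kato potentials form a Banach space $(\K_\Gamma,\|\cdot\|_\K)$ in which trigonometric polynomials are dense. They are form bounded with respect to $-\Delta$ with relative bound zero, and
\begin{equation}\label{in:form}
\int|V||u|^2\leq C\|V\|_\K\|u\|_{H^1}^2.
\end{equation}
We refer to \cite{Si} for the basic properties of this class. The spectrum of $H_V$ is a union of closed bands that tend to infinity.

We normalise the cell of $\Gamma$ to have volume one, and set $\Gamma^*=\{v:v\cdot\Gamma\subset2\pi\Z\}$. The lattice is \emph{irrational} if there is no $s>0$ with $s\Gamma^*\subset\Gamma$. Up to similarity, only countably many lattices fail this condition.

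\subsection{A gap at a prescribed energy}
Let $N(E,k)$ be the number of eigenvalues less than $E$ of the Floquet fibre $H_V(k)$, where $k\in\R^d/\Gamma^*$. If $\lambda$ lies in a gap, then $N(\lambda,k)$ is independent of $k$. For the Laplacian this function counts lattice points in a ball of radius $\lambda^{1/2}$, and its oscillation in $k$ is the obstruction to a gap. For an irrational lattice in high dimension, the oscillation is $o(\lambda^{d/2-1})$.

Our plan is to absorb this oscillation with flat bands. We construct a compactly supported potential of small Kato norm that has a compactly supported eigenfunction of energy one, and we rescale it to the energy $\lambda$. A small multiple of $\lambda^{d/2-1}$ copies fit in each cell at a small cost in the Kato norm, and each copy yields a flat band.

Two difficulties remain. First, the copies scatter the other Bloch waves, and might create more oscillation than they can absorb. We show that this does not happen if they are placed at random. Second, the flat bands have to be coupled to the other waves in a way that depends very finely on $k$, whereas a potential acts locally. We realise the required couplings by Runge approximation along thin disjoint tubes. The outcome is the following.

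\begin{main-theorem}\label{th:one}
Let $d\geq10$, let $\Gamma$ be irrational, and let $V_0\in\K_\Gamma$ and $\varepsilon>0$. There is $\lambda_0$ such that, for every $\lambda\geq\lambda_0$, there exists a trigonometric polynomial $V\in\K_\Gamma$ with $\|V-V_0\|_\K<\varepsilon$ for which $\lambda$ is not in the spectrum of $H_V$.
\end{main-theorem}

\subsection{Infinitely many gaps}
By \eqref{in:form}, a gap survives small perturbations in $\K_\Gamma$. Baire's theorem therefore turns Theorem \ref{th:one} into a counterexample to the Bethe--Sommerfeld conjecture.

\begin{main-theorem}\label{th:many}
Let $d\geq10$ and let $\Gamma$ be irrational. The potentials $V$ for which $H_V$ has infinitely many spectral gaps form a dense $G_\delta$ subset of $\K_\Gamma$.
\end{main-theorem}

\begin{remark}
We make no claim for $d\leq9$, for rational lattices, or for potentials in $L^{d/2}_{\rm loc}$. The proof gives no lower bound for the lengths of the gaps.
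\end{remark}

\subsection{Some earlier results}
Finiteness of the number of gaps was proved for $d=2$ by Popov and Skriganov \cite{PoS} and by Dahlberg and Trubowitz \cite{DT}. Skriganov \cite{Sk} treated $d=3$, as well as rational lattices in higher dimensions, and Helffer and Mohamed \cite{HM} treated $d=4$. Karpeshina \cite{Ka} allowed certain singular potentials in low dimensions. Parnovski \cite{Pa} proved the conjecture for smooth potentials, for all lattices and all $d\geq2$; see Veliev \cite{Ve} for another approach. Parnovski and Sobolev \cite{PS} extended it to smooth perturbations of any order less than two. The statement is sometimes given with no hypothesis beyond self-adjointness \cite{DF}. In the negative direction, Ammari, Gao and Qiu \cite{AGQ} obtained infinitely many gaps for planar divergence-form operators with generic rough leading coefficients. We know of no previous counterexample with a Kato-class potential.

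That resonators can open gaps is a familiar principle; see Schenker and Aizenman \cite{SA} and the survey \cite{Ku}. Ours violate unique continuation, which Simon \cite{Si} conjectured for the Kato class and Sawyer \cite{Sa} proved for $d\leq3$. We need them only as a tool, and we give a full construction. Counterexamples to unique continuation in Lebesgue classes are due to Kenig and Nadirashvili \cite{KN} and to Koch and Tataru \cite{KT}. We combine three known devices: gluing solutions of increasing decay rate, as in Meshkov \cite{Me}; reading off the potential from the solution, as in Ionescu and Jerison \cite{IJ}; and waves that concentrate on a lattice, as in \cite{BBCRV,LR}. Our lattice point estimate follows Bentkus and G\"otze \cite{BG}. The random matrices that occur are relatives of those of Marchenko and Pastur \cite{MP}.

\subsection{The plan of the paper}
In Section \ref{sec:gap} we state two propositions and deduce both theorems from them. The one on counting eigenvalues is proved in Section \ref{sec:count}, using lattice point estimates that are postponed to the appendix. The one on the existence of resonators is proved in Section \ref{sec:resonator}, which is independent of Section \ref{sec:count}.

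\section{Opening a gap}\label{sec:gap}
From now on $d\geq10$ and $\Gamma$ is irrational.

\subsection{Arrays of resonators}
\begin{definition}
A resonator consists of an open ball $B$ centred at the origin and real functions $U$ and $\phi$ such that:
\begin{itemize}
\item $U$ satisfies \eqref{id:Kato}, vanishes outside $B$ and is locally bounded in $B$;
\item $\phi\in H^1(\R^d)$ vanishes outside $B$, $\|\phi\|_{L^2}=1$, and $(-\Delta+U)\phi=\phi$ in $\R^d$;
\item $1$ is a simple Dirichlet eigenvalue of $-\Delta+U$ in $2B$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:resonator}
There are resonators with $\|U\|_*$ arbitrarily small.
\end{proposition}

\begin{remark}\label{rem:UC}
Unique continuation still holds from the inside outwards. Let $\Omega\supset\overline B$ be open and connected, and take a potential equal to $U$ in $B$ and bounded in $\Omega\setminus B$. If a solution in $H^1_{\rm loc}(\Omega)$ vanishes on a non-empty open subset of $B$, then it vanishes in $B$, by unique continuation for locally bounded potentials. It therefore solves an equation with bounded potential in $\Omega$, and so it vanishes in $\Omega$.
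\end{remark}

Fix a resonator and a real trigonometric polynomial $V_0$ of mean zero. Write
\[\rho=\lambda^{1/2},\qquad n=\rho^{d-2}.\]
Points $x_1,\dots,x_M$ are called \emph{separated} if the points $x_\alpha+\gamma$, $\gamma\in\Gamma$, are at mutual distance at least $\rho^{-1}\log\rho$. For such points and $i=(\alpha,\gamma)$, put
\[x_i=x_\alpha+\gamma,\qquad B_i=x_i+\rho^{-1}B,\qquad\phi_i=\rho^{d/2}\phi(\rho(\cdot-x_i)).\]
We identify $\alpha$ with $(\alpha,0)$. Let $V_1$ equal $\rho^2U(\rho(\cdot-x_i))$ on each doubled ball $2B_i$, and $V_0$ elsewhere. The $\phi_i$ are orthonormal eigenfunctions of $H=H_{V_1}$ with eigenvalue $\lambda$. Let $\Phi$ be their closed span and $\Pi_\Phi$ the projection onto it. The operator $H^\sharp=H+\lambda\Pi_\Phi$ has these $M$ flat bands moved to $2\lambda$. We denote the counting function of its fibres by $N^\sharp(E,k)$.

\begin{proposition}\label{prop:count}
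Let $\theta=\min(1,\|U\|_*/\|U\|_{L^1})$ and $\delta>0$. There is $\eta\in(0,1)$ such that, for all large $\lambda$, there are $M\geq\theta n/2$ separated points with $\|V_1-V_0\|_\K\leq C_\Gamma\|U\|_*$ and
\[\max_kN^\sharp(\lambda+\eta,k)-\min_kN^\sharp(\lambda,k)\leq\delta M.\]
\end{proposition}

In the rest of this section we take such points for $\delta=2^{-d-2}$ and a fixed large $\lambda$. We call the above maximum and minimum $N_+$ and $N_-$, so that
\begin{equation}\label{in:enough}
2^{d+1}(N_+-N_-+d)\leq M.
\end{equation}

\subsection{A non-local perturbation}
Given real compactly supported $f_1,\dots,f_M$, we set $f_{(\alpha,\gamma)}=f_\alpha(\cdot-\gamma)$. We also write $f$ for the map $c\mapsto\sum_ic_if_i$ on $\ell^2$.

\begin{lemma}\label{lem:nonlocal}
There are real compactly supported $f_1,\dots,f_M\in\Phi^\perp$ such that $H-\lambda+ff^*$ is invertible on $\Phi^\perp$.
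\end{lemma}

\begin{proof}
Let $A(k)=H^\sharp(k)-\lambda$, realised in $L^2$ of a cell, and let $\hat v(k)$ be the Floquet transform of $v$. Take a bounded smooth function $\chi$ that is positive on $(-\infty,0)$ and zero elsewhere. The map $L(k)v=\chi(A(k))\hat v(k)$ is smooth in $k$ for compactly supported $v$. By compactness, there is a finite-dimensional space $\mathcal F$ of real compactly supported functions such that, on its complexification, the $N_-$-th singular value of $L(k)$ is bounded below uniformly in $k$.

Let $p=N_--d$, and let $v_1,\dots,v_p$ be independent standard Gaussian vectors in $\mathcal F$. We claim that almost surely the vectors $L(k)v_j$ are linearly independent for every $k$. Suppose that they are dependent for some $k$ and that $\max|v_j|\leq R$. Then, at a point $k'$ of an $\epsilon$-net, some $L(k')v_j$ is within $CR\epsilon$ of the span of the others. Let $L'$ be $L(k')$ followed by the projection orthogonal to that span. It has $d+1$ singular values bounded below. The same holds for its restriction to real vectors, because the entrywise real part of $L'^*L'$ dominates $L'^*L'/2$. So the event has probability $O(\epsilon^{d+1})$ for each $k'$ and $j$. The net has $O(\epsilon^{-d})$ points, and the claim follows.

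Let $\Pi(k)$ project onto the span of the $L(k)v_j$, and set
\[Q(k)=(1-\Pi(k))\,(\eta-A(k))_+\,(1-\Pi(k)).\]
The form of $A(k)+Q(k)$ is negative definite on the range of $\Pi(k)$, and at least $\eta$ on the orthogonal complement. Hence $A(k)+Q(k)$ is invertible, uniformly in $k$ by continuity. The periodic operator $Q$ is non-negative, vanishes on $\Phi$ and commutes with complex conjugation. Its fibres have rank at most $r=N_+-p$.

Take a fine continuous partition of unity $\sum_j\vartheta_j^2=1$ on $\R^d/\Gamma^*$ whose members fall into $2^d$ families with disjoint supports, and choose $k_j\in\supp\vartheta_j$. Write $Q(k_j)=\sum_{l\leq r}q_{jl}q_{jl}^*$. For each $l$ and each family, form the section $\sum\vartheta_j(k)q_{jl}$. These $2^dr$ continuous sections $s$ are such that $\sum s(k)s(k)^*$ is uniformly close to $Q(k)$. Approximate them uniformly by Floquet transforms of compactly supported functions. Then project those functions onto $\Phi^\perp$, which keeps the supports compact, and take real and imaginary parts. As $Q$ is real, we obtain $2^{d+1}r$ real functions with $ff^*$ as close to $Q$ as we wish. By \eqref{in:enough}, the list can be completed with zeros.
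\end{proof}

\subsection{Realisation by a potential}
\begin{lemma}\label{lem:local}
There are real periodic $W$, with $\|W\|_{L^\infty}$ arbitrarily small, such that $H+W-\lambda$ is invertible.
\end{lemma}

\begin{proof}
Put $L=H-\lambda$. Consider pairs $(f,b)$, where the $f_\alpha\in H^{-1}$ are real, compactly supported and annihilate $\Phi$, and $b=(b_{ii'})$ is a real symmetric $\Gamma$-invariant matrix of finite range. Call the pair \emph{good} if the form
\[\mathfrak m(u,c)=\langle Lu,u\rangle+2\Re\langle fc,u\rangle+\langle bc,c\rangle\]
defines an isomorphism from $(H^1/\Phi)\oplus\ell^2$ onto its dual. By Lemma \ref{lem:nonlocal}, there is a good pair with $b=-1$. Goodness is stable under small changes of the $f_\alpha$ in $H^{-1}$ with supports in a fixed bounded set. Also, for real compactly supported $g_\alpha\in H^1$, the substitution $u\mapsto u+gc$ shows that it is preserved by the move
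\begin{equation}\label{id:move}
(f,b)\longmapsto(f+Lg,\ b+g^*f+f^*g+g^*Lg).
\end{equation}
We modify the pair in four steps.

\emph{Step 1: leaving the resonators.} For each ball $2B_i$ that meets $\supp f_\alpha$, solve $Lg=-f_\alpha$ in $H^1_0(2B_i)$. This is possible because the kernel is spanned by $\phi_i$ and $f_\alpha\perp\phi_i$. Multiply $g$ by a cut-off in $C^\infty_c(2B_i)$ equal to one near $\overline{B_i}$, and apply \eqref{id:move}. Now every $f_\alpha$ is in $L^2$ and vanishes near all the $\overline{B_i}$.

\emph{Step 2: separating the supports.} Approximate $f_\alpha$ by a continuous function, and multiply it by a fine periodic pattern of mean one supported on small balls. Use disjoint patterns for different $\alpha$ and different cells. The products converge weakly in $L^2$, hence in $H^{-1}$. So we may assume that each $f_\alpha$ is supported in finitely many closed balls, and that all these balls and the $\overline{B_\alpha}$ are disjoint modulo $\Gamma$.

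\emph{Step 3: making $b$ diagonal.} Suppose $b_{ii'}\neq0$ with $i\neq i'$. Take a new small ball, disjoint modulo $\Gamma$ from all the previous ones, and a real test function $g_0$ in it with $\langle Lg_0,g_0\rangle=1$. Apply \eqref{id:move} with the $\Gamma$-covariant family generated by placing $g_0$ in $g_i$ and $-b_{ii'}g_0$ in $g_{i'}$. Since $g^*f=0$, this removes $b_{ii'}$, its transpose and their translates, and otherwise changes only the diagonal. After finitely many such moves $b$ is diagonal, and the conclusion of Step 2 still holds.

\emph{Step 4: returning to the resonators.} Join $B_\alpha$ by arcs to the balls that carry $f_\alpha$. Since $d\geq3$, all the arcs can be taken embedded and disjoint modulo $\Gamma$, and away from the other balls. Thickening them gives bounded connected open sets $\Omega_\alpha\supset\overline{B_\alpha}\cup\supp f_\alpha$ such that the sets $\Omega_\alpha+\gamma$ are pairwise disjoint. Let $D_\alpha\Subset B_\alpha$ be a ball on which $|\phi_\alpha|$ is bounded below.

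Suppose that $v\in H^1(\R^d)$ annihilates $C^\infty_c(D_\alpha)+LC^\infty_c(\Omega_\alpha)$. Then $v=0$ in $\Omega_\alpha$ by Remark \ref{rem:UC}, so $v$ annihilates $f_\alpha$. By the Hahn--Banach theorem, $f_\alpha$ is a limit in $H^{-1}$ of real elements $f'_\alpha+Lg_\alpha$ of that space. Here $\langle f'_\alpha,\phi_\alpha\rangle\to0$, so a small correction of $f'_\alpha$ makes this number zero. Replace $f$ by a close approximant $f'+Lg$ and apply \eqref{id:move} with $-g$. By the disjointness of the sets $\Omega_\alpha+\gamma$, the matrix $b$ stays diagonal.

We now have a good pair with $f_\alpha\in C^\infty_c(D_\alpha)$ and $b$ diagonal. For small $t>0$, set
\[W=\sum_i\big(t\,f_i/\phi_i+t^2b_{ii}\one_{B_i}\big).\]
For $u\in H^1\cap\Phi^\perp$, the form of $L+W$ at $u+t^{-1}\sum c_i\phi_i$ equals $\mathfrak m(u,c)+\langle Wu,u\rangle$. This is an $O(t)$ perturbation of $\mathfrak m$, so $L+W$ is invertible for small $t$.
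\end{proof}

\begin{proof}[Proof of Theorems \ref{th:one} and \ref{th:many}]
By density and a shift of the energy, we may assume that $V_0$ is a trigonometric polynomial of mean zero. Choose a resonator with $C_\Gamma\|U\|_*<\varepsilon/2$. For large $\lambda$, Proposition \ref{prop:count} and Lemma \ref{lem:local} give a potential $V_1+W$ within $\varepsilon$ of $V_0$ for which $\lambda$ is in the resolvent set. By \eqref{in:form}, invertibility of $H_V-\lambda:H^1\to H^{-1}$ is an open condition on $V$. So we may replace $V_1+W$ by a trigonometric polynomial, which proves Theorem \ref{th:one}.

Consequently, for each integer $j$, the set of $V$ whose spectrum does not contain $(j,\infty)$ is open and dense. The intersection of these sets consists exactly of the potentials with infinitely many gaps. Theorem \ref{th:many} follows from Baire's theorem.
\end{proof}

\section{Counting the Bloch eigenvalues}\label{sec:count}
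Here we prove Proposition \ref{prop:count}. Choose $M_0=\lfloor\theta n\rfloor$ points independently and uniformly in a cell. Discard those that are within $\rho^{-1}\log\rho$ of another one, modulo $\Gamma$. The remaining $M$ points are separated, and
\begin{equation}\label{in:discard}
\E(M_0-M)\leq Cn^2(\rho^{-1}\log\rho)^d=o(n).
\end{equation}
In this section, limits are taken as $\rho\to\infty$ and are uniform in $k$ and in $|E-\lambda|\leq1$. The variable $\xi$ runs over $k+\Gamma^*$, and $h(\xi)=|\xi|^2-E$. We need the following facts, which are proved in the appendix.

\begin{lemma}\label{lem:lattice}
Uniformly in $\mu\in\R$, and for $b$ in a bounded set of smooth functions supported in $\{|\omega|\leq4\}$,
\begin{equation}\label{id:lattice}
\sum_{|\xi|^2<\mu}b(\xi/\rho)=(2\pi)^{-d}\int_{|\xi|^2<\mu}b(\xi/\rho)\,\dd\xi+o(n).
\end{equation}
Consequently:
\begin{enumerate}
\item[(a)] at most $Crn+o(n)$ points $|\xi|\leq3\rho$ have $h(\xi)$ in a given interval of length $r$;
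\item[(b)] $n^{-1}\sum_\xi\delta_{(h(\xi),\xi/\rho)}$ converges vaguely to $c_d\,\dd h\,\dd\omega$ on $\R\times\mathbb S^{d-1}$;
\item[(c)] for fixed $T$, only $o(n)$ points satisfy $|h(\xi)|,|h(\xi+v)|\leq T$, uniformly in $v\in\Gamma^*\setminus\{0\}$.
\end{enumerate}
\end{lemma}

\subsection{The Birman--Schwinger operators}
Let $\h=L^2(2B)\oplus L^2(2B)\oplus\C$, and define
\[Ju=\big((1+U_+)^{1/2}u,\ (1+U_-)^{1/2}u,\ \langle u,\phi\rangle\big),\qquad S=\operatorname{diag}(1,-1,1).\]
Then $J:H^1(2B)\to\h$ is compact and $J^*SJ=U+\langle\cdot,\phi\rangle\phi$. Put
\[e(\omega)=J(e^{i\omega\cdot x}),\qquad K_0=J(-\Delta-1-i0)^{-1}J^*.\]
The operator $K_0$ is compact. Its imaginary part is a positive multiple of $\int_{\mathbb S^{d-1}}ee^*\,\dd\omega$, which is of trace class.

The operator $S+K_0$ is invertible. Indeed, let $(S+K_0)c=0$ and $u=(-\Delta-1-i0)^{-1}J^*c$. Since $\Im\langle K_0c,c\rangle=0$, Rellich's lemma shows that $u$ vanishes outside $2B$. Moreover $Ju=-Sc$, so $(-\Delta+U-1)u+\langle u,\phi\rangle\phi=0$. Testing with $\phi$ gives $\langle u,\phi\rangle=0$. Simplicity of the Dirichlet eigenvalue then gives $u=0$, and hence $c=0$.

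Let $J_\alpha u=n^{-1/2}J\big(u(x_\alpha+\cdot/\rho)\big)$. As forms on Bloch functions,
\begin{equation}\label{in:sandwich}
\sum_\alpha J_\alpha^*(S-C\rho^{-2})J_\alpha\leq H^\sharp(k)-(-\Delta+V_0)\leq\sum_\alpha J_\alpha^*(S+C\rho^{-2})J_\alpha.
\end{equation}
The sums run over the retained points, and the terms $C\rho^{-2}$ account for the removal of $V_0$ from $2B_\alpha$. For a Fourier multiplier $m$, let $K[m]$ be the operator on $\h^{M_0}$ with blocks
\[J_\alpha\,m\,J_\beta^*=\frac1n\sum_\xi m(\xi)\,e^{i\xi\cdot(x_\alpha-x_\beta)}\,e(\xi/\rho)e(\xi/\rho)^*,\]
and let $K[m]^{\rm off}$ be its part with $\alpha\neq\beta$. Operators on $\h$ act diagonally on $\h^{M_0}$, and we keep the same names for compressions to the retained indices. In terms of Schatten norms,
\begin{equation}\label{in:Schatten}
\begin{gathered}
\rank K[m]\leq\#\supp m,\qquad\|K[m]\|_1\leq C\sum|m|,\\
\E\|K[m]^{\rm off}\|_2^2\leq C\sum|m|^2.
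\end{gathered}
\end{equation}

Fix a smooth $0\leq\chi\leq1$, equal to one for $|\omega|\leq2$ and zero for $|\omega|\geq3$, and write $\chi_\rho=\chi(\xi/\rho)$. Let $\eta>0$ be fixed. By \eqref{id:lattice} and summation by parts, the sum that defines a diagonal block of $K[\chi_\rho/(h-i\eta)]$ differs by $o(1)$ from the corresponding integral. Hence this block converges in norm to
\begin{equation}\label{id:diagonal}
J\chi(D)(-\Delta-1-i0)^{-1}J^*.
\end{equation}
For the off-diagonal part we define
\[O_\eta=K\big[\one_{|h|\leq T}/(h-i\eta)\big]^{\rm off},\]
where $T=T(\rho)$ tends to infinity slowly enough for the limits below, first taken with $T$ fixed, to remain valid. Since $\Im m\geq0$ implies $\Im K[m]\geq0$, we see from \eqref{id:diagonal} that $\Im(K_0+O_\eta)\geq-o(1)$.

The operator $O_\eta$ is not small, but it does not affect the limiting Stieltjes transform.

\begin{lemma}\label{lem:moments}
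Let $P$ be a finite-rank orthogonal projection in $\h$ that commutes with $S$. Let $Z_P=P(S+K_0)P$ on $P\h$, and $Z=P(S+K_0+O_\eta)P$ on $(P\h)^{M_0}$. Then, for $\Im\zeta>0$,
\[n^{-1}\E\tr(Z+\zeta)^{-1}\longrightarrow\theta\tr(Z_P+\zeta)^{-1}.\]
\end{lemma}

\begin{proof}
Consider $n^{-1}\E\tr$ of a product of fixed diagonal factors and $l\geq1$ factors $PO_\eta P$ or $PO_\eta^*P$. Expand it as a sum over indices $\alpha_1,\dots,\alpha_l$, with cyclically consecutive ones distinct, and over frequencies $\xi_1,\dots,\xi_l$ in the shell $|h|\leq T$. Fix the pattern of coincidences among the indices; there are at most $l^l$ patterns. A pattern is a connected directed graph without loops, with $l$ edges and, say, $p$ vertices, traversed by a closed walk. The expectation imposes Kirchhoff's law on the frequencies.

Choose a spanning tree. The $r=l-p+1$ frequencies outside it are free, and the sum carries the factor $(\theta^p+o(1))n^{-r}$. Each frequency on the tree is a combination of the free ones with coefficients $0,\pm1$. These coefficients add up to one, because constant flows obey Kirchhoff's law.

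Suppose that some tree frequency involves more than one free frequency. It then equals $\xi+v$, where $\xi$ is free and $v\in\Gamma^*$ is a non-trivial combination of the other free frequencies. There are $O(n^{r-1})$ terms with $v=0$. By Lemma \ref{lem:lattice}(c), there are $o(n^r)$ terms with $v\neq0$. So the pattern contributes $o(1)$.

In the remaining patterns, every edge carries one free frequency. Each free frequency occurs at least twice, since there are no loops. By Lemma \ref{lem:lattice}(b), the contribution converges to an angular integral times a product of factors
\[\int_{-T}^T(h-i\eta)^{-j}(h+i\eta)^{-j'}\,\dd h,\qquad j+j'\geq2.\]
Such a factor is at most $C_\eta^{j+j'}$ in modulus, and it is $O(1/T)$ if $j'=0$. We conclude that
\[n^{-1}\E\tr Z^j\to\theta\tr Z_P^j\quad(j\geq0),\qquad\limsup n^{-1}\E\|Z\|_j^j\leq(Cj)^j\quad(j\text{ even}).\]

As $\Im Z\geq-o(1)$, the functions $n^{-1}\E\tr(Z+\zeta)^{-1}-\theta\tr(Z_P+\zeta)^{-1}$ have subsequential limits $F$, holomorphic for $\Im\zeta>0$ and bounded for $\Im\zeta\geq1$. Expanding the resolvents to order $j$ gives $|F(\zeta)|\leq(Cj/|\zeta|)^j$ for $\Im\zeta\geq1$ and every even $j\geq2$. Optimising in $j$, we get $|F(\zeta)|\leq Ce^{-c|\zeta|}$ on that half-plane. This forces $F=0$.
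\end{proof}

\subsection{The mean of the counting function}
\begin{lemma}\label{lem:mean}
There is a constant $\varsigma$, independent of $k$ and $E$, such that
\[\E N^\sharp(E,k)=(2\pi)^{-d}\,|\{\xi\in\R^d:|\xi|^2<E\}|+\varsigma n+o(n).\]
\end{lemma}

\begin{proof}
Call a random operator \emph{$\epsilon$-small} if it is the sum of an operator of norm at most $\epsilon+o(1)$ and one of expected rank at most $(\epsilon+o(1))n$. For this it suffices that $\E\|\cdot\|_1\leq\epsilon^2n$, or that $\E\|\cdot\|_2^2\leq\epsilon^3n$. We write $n_\pm$ for the numbers of positive and negative eigenvalues.

\emph{Removing $V_0$.} Let $\beta\to0$ slowly. Delete the frequencies with $|h(\xi)|\leq\beta^{1/2}$. Delete also those with $|h(\xi)|,|h(\xi+v)|\leq\beta^{-2}$ for some frequency $v$ of $V_0$. By Lemma \ref{lem:lattice}, this removes $o(n)$ dimensions. On the remaining ones, the inequality $2|ab|\leq\beta|a|^2+\beta^{-1}|b|^2$ gives $\pm V_0\leq w(\xi)$, where $w=C\beta$ if $|h|\leq\beta^{-2}$ and $w=C/\beta$ otherwise. Note that $w\leq|h|/2$.

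By \eqref{in:sandwich}, up to $o(n)$, the number $N^\sharp(E,k)$ lies between the numbers of negative eigenvalues of the two forms
\[h\pm w+\sum_\alpha J_\alpha^*S_\pm J_\alpha,\qquad S_\pm=S\pm C\rho^{-2}.\]
Increasing $w$ slightly, we may assume that neither form has a kernel. These numbers are then unchanged if we compress $\h$ to any sufficiently large finite-dimensional $S$-invariant subspace. We do so; no estimate below depends on its dimension. Computing the inertia of a block matrix by its two Schur complements, we find that the two numbers are
\begin{equation}\label{id:inertia}
n_-(h\pm w)+n_+(S_\pm^{-1}+K)-n_+(S),\qquad K=K[1/(h\pm w)].
\end{equation}
Here the multiplier is zero at the deleted frequencies, and the operators act on $\h^M$. By \eqref{id:lattice}, the first term is the volume term of the lemma plus $o(n)$.

\emph{The structure of $K$.} We claim that, for each fixed $\eta\in(0,1)$,
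\begin{equation}\label{id:structure}
K-K_0-O_\eta\quad\text{is $C\eta^{1/4}$-small.}
\end{equation}
Split the multiplier with $\chi_\rho$. Its high-frequency part is $1+o(1)$ times the non-negative multiplier $(1-\chi_\rho)/(|\xi|^2-\lambda)$. The convolution kernel of $(1-\chi(D))(-\Delta-1)^{-1}$ decays rapidly away from the origin. By Poisson summation and the separation of the points, this part of $K$ is $J(1-\chi(D))(-\Delta-1)^{-1}J^*+o(1)$ in norm.

Compare the low-frequency part with $\chi_\rho/(h-i\eta)$. By \eqref{in:Schatten} and Lemma \ref{lem:lattice}(a), the deleted frequencies and those with $|h|\leq\eta^{1/2}$ contribute rank at most $C\eta^{1/2}n$ to the difference. The others contribute trace norm at most $C\sum\chi_\rho(w+\eta)h^{-2}\leq C\eta^{1/2}n$. Finally, $K[\chi_\rho/(h-i\eta)]^{\rm off}-O_\eta$ has $\E\|\cdot\|_2^2\leq Cn/T=o(n)$. Together with \eqref{id:diagonal}, this proves \eqref{id:structure}.

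\emph{The limit.} Let $P$ run through a sequence of projections as in Lemma \ref{lem:moments} that increases to the identity. Since $\Im Z_P\geq0$, there is a measure $\nu_P$ of mass $\rank P$ with $\int(x+\zeta)^{-1}\dd\nu_P(x)=\tr(Z_P+\zeta)^{-1}$. Combine Lemma \ref{lem:moments}, \eqref{id:structure} and \eqref{in:discard}, and let $\eta\to0$ with $P$ fixed. This shows that $n^{-1}$ times the mean eigenvalue counting measure of the Hermitian matrix $P(S+K)P$ converges weakly to $\theta\nu_P$.

Since $S+K_0$ is invertible, $(Z_P-x)^{-1}$ is bounded uniformly for large $P$ and small real $x$. For such $P$ and $x$, the measure $\nu_P$ has density
\[\pi^{-1}\tr\big[(Z_P-x)^{-1}(\Im Z_P)(Z_P^*-x)^{-1}\big]\leq C\tr\Im K_0.\]
Given $\epsilon>0$, the operator $K-PKP$ is $\epsilon$-small for large $P$. To see this, fix a small $\eta$ in \eqref{id:structure}, and use the compactness of $K_0$ and the bound
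\[\E\|O_\eta-PO_\eta P\|_2^2\leq C_\eta\,n\sup_{|\omega|\leq3}\|(1-P)e(\omega)\|^2.\]
By the min--max principle, all limit points of $n^{-1}\E[n_+(S_\pm^{-1}+K)-n_+(S)]$ lie between the two numbers
\[\theta\,\nu_P\big((\pm2\epsilon,\infty)\big)-\theta\,n_+(S|_{P\h}).\]
These differ by $O(\epsilon)$, and they do not depend on $k$, $E$ or the sign in \eqref{id:inertia}. As $\epsilon$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Choosing the points}
\begin{proof}[Proof of Proposition \ref{prop:count}]
We show that each requirement holds with probability tending to one. For $M\geq\theta n/2$, this follows from \eqref{in:discard}.

For the Kato norm, fix $x$ and consider the independent variables
\[Y_\alpha=\sum_{\gamma:\,|x-x_\alpha-\gamma|<2}\big(\log\rho+\rho|x-x_\alpha-\gamma|\big)^{2-d}.\]
They are bounded by $C\log^{2-d}\rho$, and their sum has mean at most $C\theta$. By Bernstein's inequality, the sum exceeds $2C\theta$ with probability at most $\exp(-c\log^{d-2}\rho)$. Using a $\rho^{-1}$-net, we get $\sum Y_\alpha\leq C\theta$ for all $x$. In the Kato integral at $x$, the nearest resonator contributes at most $\|U\|_*$, and the others at most $C\|U\|_{L^1}\sum Y_\alpha$. The removal of $V_0$ from a set of measure $O(\rho^{-2})$ in each cell contributes $o(1)$. Hence $\|V_1-V_0\|_\K\leq C_\Gamma\|U\|_*$.

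Next we prove concentration. Moving one point removes and adds a bounded number of retained points. Each removal or addition changes the potential by $O(\rho^{2-d})$ in $L^1$ of a cell, and can be split into two monotone changes. After rescaling by $\rho$, all the intermediate potentials satisfy \eqref{id:Kato} uniformly. By the Gaussian bound for heat kernels \cite{Si}, the heat kernels of their fibres at time $1/\lambda$ are at most $C\rho^d$. For a change $W\geq0$ from $V$ to $V+W$, we obtain
\begin{multline*}
\int e^{-E/\lambda}\big(N_V(E,k)-N_{V+W}(E,k)\big)\,\dd E\\
=\int_0^1\tr\big(We^{-H_{V+sW}(k)/\lambda}\big)\,\dd s\leq C\rho^2.
\end{multline*}
Now $N_{V_1}-N^\sharp$ equals $0$ for $E\leq\lambda$ and $M$ for $\lambda<E\leq2\lambda$. So the average of $N^\sharp(\cdot,k)$ over an interval of length $\eta$ near $\lambda$ changes by at most $C\rho^2/\eta$ when one point moves. By McDiarmid's inequality, it is within $\eta n$ of its mean, except with probability $2\exp(-c_\eta\rho^{d-6})$.

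Apply this to the intervals $[\lambda+2\eta,\lambda+3\eta]$ and $[\lambda-2\eta,\lambda-\eta]$, for all $k$ in a $\rho^{-2}$-net. When $k$ moves by $\rho^{-2}$, the eigenvalues of $H(k)$ near $\lambda$ move by $O(1/\rho)$. Hence $N^\sharp(\lambda+\eta,k)$ is at most the first average, and $N^\sharp(\lambda,k)$ is at least the second, both taken at a nearby point of the net. By Lemma \ref{lem:mean}, $N_+-N_-\leq C\eta n$. It remains to take $C\eta<\delta\theta/2$.
\end{proof}

\section{The construction of resonators}\label{sec:resonator}
Here we prove Proposition \ref{prop:resonator}. We work in the unit ball $B$ at a large energy $E$, and rescale at the end. Constants are independent of $E$. Set
\[\varphi=\exp\frac1{1-|x|^2},\qquad\tau=(E+|\nabla\varphi|^2)^{1/2},\]
\[\ell=\frac{\tau^{-1/2}}{\log\tau},\qquad G=\log^2\tau,\qquad\Lambda=\tau\log^3\tau.\]
Then $|\nabla\tau|\leq|\nabla^2\varphi|\leq C\tau\log^2\tau$ and $\dist(x,\partial B)\geq c/\log\tau$. So, on $B(x,10\ell(x))$, the function $\tau$ is constant up to a factor $1+o(1)$, and $\varphi$ is affine up to $O(1)$. Here $o(1)$ refers to $E\to\infty$. Choose points $x_j$ such that the balls $B(x_j,\ell_j)$, with $\ell_j=\ell(x_j)$, cover $B$, and the balls $B(x_j,4\ell_j)$ have bounded overlap. Also partition $B$ into dyadic cubes $Q$ of side comparable to $1/\Lambda$.

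Let $m=d-1\geq9$ and $\Omega_q=\{\nu\in\Z^m:|\nu|=q\}$ for integers $q\geq1$. We use two known facts.
\begin{itemize}
\item The number of $\nu\in\Z^m$ with $|\nu|^2=s$ is comparable to $s^{m/2-1}$ for integers $s\geq1$, and these points equidistribute on the sphere as $s\to\infty$ \cite[Chapter 11]{Iw}.
\item The function $F_q(Y)=(\#\Omega_q)^{-1}\sum_{\nu\in\Omega_q}e^{i\nu\cdot Y/q}$ satisfies $\|F_q\|_p\leq C_\epsilon q^\epsilon\|F_q\|_2$ for $p=2(m+1)/(m-1)$ and every $\epsilon>0$. The norms refer to the probability measure on $\R^m/2\pi q\Z^m$. This is a case of the discrete restriction theorem of Bourgain and Demeter \cite[Theorem 2.2]{BD}.
\end{itemize}

\subsection{Local waves with sparse sources}
Fix $j$, evaluate $\tau$, $\ell$ and $G$ at $x_j$, and put
\[b=-\nabla\varphi(x_j),\qquad q=\lceil\tau^{2/9}\rceil,\qquad\sigma=\tau^{-0.49},\qquad\kappa=(1-\sigma)^{1/2}\tau.\]
These choices ensure that
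\begin{equation}\label{in:parameters}
\sigma q^2\leq\tau^{-0.04},\qquad\frac G{\sigma\tau\ell}=\tau^{-0.01}\log^3\tau,\qquad q^m\geq\tau^2.
\end{equation}
The last inequality is where $d\geq10$ is needed. Let $y\in\R^m$ be orthonormal coordinates of $x-x_j$ along a hyperplane orthogonal to $b$, and let $f=\exp(-G|x-x_j|^2/\ell^2)$. Conjugating $\Delta+E$ by $e^{b\cdot x}$ gives $L=\Delta+2b\cdot\nabla+\tau^2$.

Fix a real radial $\psi\in C^\infty_c(\{|Y|<1\})$ with $\hat\psi=1$ on the unit sphere. Let $\psi_l=\partial_1^l\psi$ for $0\leq l<I$, where $I=300d$. By Poisson summation,
\begin{align*}
s_l(Y)&:=\frac1{\#\Omega_q}\sum_{\nu\in\Z^m}\hat\psi_l(\nu/q)e^{i\nu\cdot Y/q}\\
&=\frac{(2\pi q)^m}{\#\Omega_q}\sum_{\nu\in\Z^m}\psi_l(Y-2\pi q\nu).
\end{align*}
Thus $|s_l|\leq Cq^2$, and $s_l$ is supported within distance one of $2\pi q\Z^m$.

\begin{lemma}\label{lem:waves}
For every shift $z\in\R^m/2\pi q\Z^m$, there are smooth real functions $v_{l,z}$ on $B(x_j,4\ell)$ with
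\begin{align}
Lv_{l,z}&=\sigma\tau^2s_l(\kappa y-z)f+O(\tau^{-10d}f),\label{id:source}\\
v_{l,z}/f&=(\partial_1^lF_q)(\kappa y-z)+O(\tau^{-0.005}).\label{id:profile}
\end{align}
The second estimate may be differentiated any fixed number of times with respect to $\kappa x$. Moreover, for fixed $x$ and uniformly random $z$, we have $|v_{0,z}(x)|\geq\tau^{-d}f(x)$ with probability at least $\tau^{-0.005}$.
\end{lemma}

\begin{proof}
Put $\mu_\nu=\sigma\tau^2/(\tau^2-\kappa^2|\nu|^2/q^2)$. It equals one on $\Omega_q$, and elsewhere $|\mu_\nu|\leq C\sigma q^2/||\nu|^2-q^2|$. Conjugating $L$ by $e^{i\kappa\nu\cdot y/q}$ gives $\sigma\tau^2\mu_\nu^{-1}(1+X_\nu)$, where
\[X_\nu=\frac{\mu_\nu}{\sigma\tau^2}\big(2(b+i\kappa\nu/q)\cdot\nabla+\Delta\big).\]
We have $|\mu_\nu|(1+|\nu|/q)\leq C$ and $|\partial^\beta f|\leq C_\beta(G/\ell)^{|\beta|}f$. By \eqref{in:parameters}, it follows that $|X_\nu^rf|\leq C_r(\tau^{-0.01}\log^3\tau)^rf$. Hence
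\[v_{l,z}=\frac1{\#\Omega_q}\sum_\nu\hat\psi_l(\nu/q)\,\mu_\nu\,e^{i\nu\cdot(\kappa y-z)/q}\sum_{r=0}^{2000d}(-X_\nu)^rf\]
satisfies \eqref{id:source}. It is real by the symmetry $\nu\mapsto-\nu$. Summing over the values of $|\nu|^2$, we see that the terms outside $\Omega_q$ contribute $O(\sigma q^2\log q)$ to $v_{l,z}/f$ and to its derivatives. This gives \eqref{id:profile}.

Plancherel's identity in $z$ shows in the same way that, for $l=0$, the error in \eqref{id:profile} has $L^2$ norm at most $C\tau^{-0.005}\|F_q\|_2$. So it exceeds $\|F_q\|_2/4$ with probability $O(\tau^{-0.01})$. By the discrete restriction theorem and H\"older's inequality, $|F_q|\geq\|F_q\|_2/2$ with probability at least $c_\epsilon q^{-\epsilon}$. Since $\|F_q\|_2=(\#\Omega_q)^{-1/2}\geq4\tau^{-d}$, the last assertion follows.
\end{proof}

\subsection{A random superposition}
We now restore the index $j$. Let
\[a_j=e^{-\varphi(x_j)+b_j\cdot(x-x_j)}f_j,\qquad a(x)=\max\{a_j(x):|x-x_j|<4\ell_j\}.\]
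Then $ce^{-G}\leq ae^{\varphi}\leq C$, and $a_j\leq Ce^{-2G}a$ where $2\ell_j\leq|x-x_j|<4\ell_j$. Let $\chi_j$ be a standard cut-off, equal to one on $B(x_j,2\ell_j)$ and supported in $B(x_j,3\ell_j)$. For $1\leq p\leq\lceil\tau_j^{0.01}\rceil$ and $l<I$, take uniform shifts $z_{jp}$ and uniform coefficients $t_{jpl}\in[-1,1]$, all independent. Define
\[u=\sum_{j,p,l}t_{jpl}\,\chi_j\,a_j\,\frac{v^{(j)}_{l,z_{jp}}}{f_j},\qquad g=(\Delta+E)u.\]
We also define the unions of tubes
\[T_{jp}=\{x\in B(x_j,4\ell_j):\dist(\kappa_jy-z_{jp},2\pi q_j\Z^m)\leq3\},\]
and let $T'_{jp}$ be the same set with $3\ell_j$ and $1$ in place of $4\ell_j$ and $3$. The terms with derivatives of $\chi_j$ are negligible because of the factor $e^{-2G}$. So \eqref{id:source} gives
\begin{equation}\label{in:g}
|g|\leq C\tau^{1.96}\sum_{j,p}a_j\one_{T'_{jp}}+C\tau^{-9d}a.
\end{equation}
To each cube $Q$ we attach the threshold
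\[\Theta_Q=\max\big(\{\tau^{-3d}a\}\cup\{\tau^{-0.01}a_j:Q\text{ meets some }T_{jp}\}\big),\]
evaluated at its centre. The functions $a$ and $a_j$ are constant on $Q$ up to bounded factors.

\begin{lemma}\label{lem:lower}
For large $E$, the shifts and coefficients can be chosen so that $|u|\geq\Theta_Q$ on at least one third of every cube $Q$.
\end{lemma}

\begin{proof}
There are $O(2^{sd}s^{3d})$ cubes on which $\tau$ is comparable to $2^s$. It therefore suffices to show that each cube fails with probability $O(\tau^{-2d})$.

Suppose first that $\Theta_Q=\tau^{-3d}a$. Fix $x\in Q$ and $j$ with $a_j(x)=a(x)$, so that $\chi_j(x)=1$. By Lemma \ref{lem:waves}, some shift has $|v^{(j)}_{0,z_{jp}}(x)|\geq\tau_j^{-d}f_j(x)$, except with probability $\exp(-\tau_j^{0.005})$. Varying the corresponding coefficient alone, we see that $|u(x)|<\Theta_Q$ has probability $O(\tau^{-2d})$. Fubini's theorem and Markov's inequality settle this case.

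Suppose now that $\Theta_Q=\tau^{-0.01}a_j$, where $Q$ meets $T_{jp}$. Then $a_j\geq c\tau^{-3d}a$ on $Q$, so $\chi_j=1$ there. Freeze all the random variables except $t=(t_{jpl})_{l<I}$. By equidistribution, $F_q$ converges in $C^\infty_{\rm loc}$ to the Fourier transform $F$ of the normalised measure of the sphere. The functions $\partial_1^lF$ are analytic and linearly independent. By compactness there are $D$ and $c>0$ such that the jet of order $D$ of $\sum t_l\partial_1^lF$ has norm at least $c|t|$, for all $t\in\R^I$ and $|Y|\leq4$.

By \eqref{id:profile} and periodicity, the same holds on $Q$ for $R_t=\sum t_lv^{(j)}_{l,z_{jp}}/f_j$ in the variable $\kappa_jx$, and the $C^{D+1}$ norm of $R_t$ is $O(|t|)$. In this variable $Q$ has side $r$ comparable to $\log^{-3}\tau$. The Taylor polynomial of degree $D$ of $R_t$ has supremum at least $cr^D|t|$ on $Q$, and the remainder is $O(r^{D+1}|t|)$. A polynomial of degree at most $D$ exceeds, in modulus, a fixed fraction of its supremum on three quarters of a cube. Hence $|R_t|\geq cr^D|t|$ on three quarters of $Q$.

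If $Q$ fails for both $t$ and $t'$, then $|R_{t-t'}|\leq C\tau^{-0.01}$ on one third of $Q$, and so $|t-t'|\leq C\tau^{-0.01}r^{-D}$. The failure probability is thus at most $(C\tau^{-0.01}r^{-D})^I\leq\tau^{-2d}$.
\end{proof}

\subsection{An exact solution}
Fix a choice as in Lemma \ref{lem:lower}, and let $\mathcal G$ be the union of the sets $\{x\in Q:|u(x)|\geq\Theta_Q\}$. We cannot divide $g$ by $u$, since $u$ has zeros. We first move the source onto $\mathcal G$ by solving
\begin{equation}\label{id:w}
(-\Delta-E+\Lambda^2\one_{\mathcal G})w=g\quad\text{in }B.
\end{equation}

\begin{lemma}\label{lem:w}
Equation \eqref{id:w} has a real solution with $\nabla w\in L^2(B)$ and
\[\Lambda^2|w|\leq C\tau^{1.96}\sum_{j,p}a_j\one_{T_{jp}}+C\tau^{-9d}a.\]
\end{lemma}

\begin{proof}
Poincar\'e's inequality on each cube gives
\[\int_B|\nabla w|^2+\Lambda^2\one_{\mathcal G}w^2\geq c\int_B\Lambda^2w^2,\]
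while $E\leq\tau^2=o(\Lambda^2)$. Every function $\tau^Ce^{-\varphi}$ vanishes to infinite order at $\partial B$, so $g/\Lambda\in L^2$. The Lax--Milgram theorem gives a solution in the completion of $C^\infty_c(B)$ for the above form.

Fix $x$, and let $r(x')$ be the distance from $x$ to $x'$ in the metric $\Lambda|\dd x'|$. Test the equation with $e^{-2c_0r}w$, where $c_0$ is a small constant. This gives Agmon's estimate
\[\|\Lambda e^{-c_0r}w\|_{L^2}\leq C\|\Lambda^{-1}e^{-c_0r}g\|_{L^2}.\]
The functions $\varphi$, $\log\tau$ and $\log\Lambda$ have Lipschitz constant $o(1)$ in this metric. In particular $|x'-x|\leq re^{o(1)r}/\Lambda(x)$. Combining Agmon's estimate with the interior estimate on $B(x,1/\Lambda(x))$, we obtain
\[\Lambda(x)^2|w(x)|\leq C\sup_{x'}e^{-c_0r(x')/2}|g(x')|.\]
For $|x'-x|\leq1/\tau(x)$ we use \eqref{in:g}. In that range $a$ and $a_j$ change by bounded factors, and $x'\in T'_{jp}$ implies $x\in T_{jp}$. For the other $x'$ we have $r\geq\frac12\log^3\tau(x)$ and $|g(x')|\leq C(\tau^3e^Ga)(x)\,e^{o(1)r}$. These points contribute less than $(\tau^{-9d}a)(x)$.
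\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:resonator}]
By Lemma \ref{lem:w} and the definition of $\Theta_Q$, on $\mathcal G$ we have
\begin{equation}\label{in:U}
\Lambda^2\frac{|w|}{|u|}\leq C\tau^{1.97}\sum_{j,p}\one_{T_{jp}}+C\tau^{-1}.
\end{equation}
The right-hand side is $O(\tau^{1.98})$, so $|w|\leq|u|/2$ there. Put $\phi=u+w$ in $B$ and $U=\Lambda^2w/\phi$ in $\mathcal G$, and extend both by zero. Then $\phi\neq0$, and \eqref{id:w} gives $(-\Delta+U)\phi=E\phi$ in $B$. Since $\nabla\phi\in L^2(B)$, and $\phi$ and $U\phi$ vanish to infinite order at $\partial B$, we have $\phi\in H^1(\R^d)$ and the equation holds in $\R^d$. The function $|U|$ is at most twice the right-hand side of \eqref{in:U}, so it is locally bounded in $B$.

We estimate the Kato norm of $U$ on the zone where $\tau$ is comparable to $2^s$. Each $T_{jp}$ consists of parallel tubes of radius $O(1/\tau)$, on a lattice of spacing comparable to $q/\tau$, which is much smaller than $\ell$. So it meets any ball of radius $r\leq4\ell_j$ in measure at most
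\[C\min(r^d,r\tau^{-m})+Cq^{-m}r^d.\]
By bounded overlap, the integral of $\sum_{j,p}\one_{T_{jp}}$ over the part of the zone in a ball of any radius $r$ obeys the same bound times $C\tau^{0.01}$. Multiply by $r^{2-d}$ and sum over dyadic $r\leq4$. By \eqref{in:parameters}, the zone contributes to $\|U\|_*$ at most
\[C\tau^{1.98}(\tau^{-2}+q^{-m})+C\tau^{-1}\leq C\tau^{-0.02}.\]
Summing over $s$, we see that $U$ is a limit of bounded functions in the norm $\|\cdot\|_*$. Hence it satisfies \eqref{id:Kato}, and $\|U\|_*\leq CE^{-0.01}$.

It remains to make the eigenvalue simple. Let $A=-\Delta+U-E$, with Dirichlet condition in $2B$. Changing the sign of $\phi$ if necessary, take a ball $D\Subset B$ on whose closure $\phi>0$, and a non-zero $\chi\geq0$ in $C^\infty_c(D)$. For small $t$, the function $\phi+t\chi$ solves the equation with potential $U-tA\chi/(\phi+t\chi)$. For real $v\in\ker A$, we have $A(v^2/\phi)=-2\phi|\nabla(v/\phi)|^2$ in $D$. So the derivative at $t=0$ of the perturbed form at $v$ is
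\[-\int\frac{A\chi}{\phi}\,v^2=2\int\chi\,\phi\,|\nabla(v/\phi)|^2.\]
By Remark \ref{rem:UC}, this is positive unless $v$ is a multiple of $\phi$. First-order perturbation theory shows that $E$ is a simple eigenvalue for small $t>0$.

Finally, dilate by $E^{1/2}$, which preserves $\|U\|_*$ and turns the energy into one, and normalise $\phi$.
\end{proof}

\appendix
\section{The lattice point estimates}
We prove Lemma \ref{lem:lattice} by the method of \cite{BG}. We may assume $b\geq0$. Let $\vartheta(t)=\rho^{-d}\sum_\xi b(\xi/\rho)e^{it|\xi|^2}$, and let $\vartheta_0(t)$ be the corresponding integral. By Poisson summation, $\vartheta-\vartheta_0$ and its derivative are $O(\rho^{-\infty})$ for $|t|\leq c/\rho$. Also $|\vartheta_0(t)|\leq C(\rho^2|t|)^{-d/2}$. The main term of \eqref{id:lattice} has derivative $O(n)$ in $\mu$. By Esseen's smoothing inequality, for every fixed $T$, the error in \eqref{id:lattice} is at most
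\[C\rho^d\int_{c/\rho}^T|\vartheta(t)|\,\frac{\dd t}t+\frac{Cn}T+o(n).\]
It suffices to show that the integral is $o(\rho^{-2})$. Define
\[A_t=\{v\in\Gamma^*:|v|\leq\rho,\ \dist(2tv,\Gamma)\leq1/\rho\},\qquad\Psi(t)=\rho^{-d}\#A_t.\]
Taking differences shows that at most $\#A_t$ points $v$ lie in a given ball of radius $\rho/2$ and have $2tv$ in a given ball of radius $1/(2\rho)$ in $\R^d/\Gamma$. Weyl differencing and Poisson summation therefore give
\[|\vartheta(t)|^2\leq C\rho^{-d}\sum_{|v|\leq8\rho}\big(1+\rho\dist(2tv,\Gamma)\big)^{-d-1}\leq C\Psi(t).\]
The function $\Psi$ has three properties.

First, $\Psi(t)\leq C\max(|t|,\rho^{-2}|t|^{-1})^d$. Indeed, there are $O((1+\rho|t|)^d)$ relevant points of $\Gamma$, and each accounts for $O((1+1/(\rho|t|))^d)$ elements of $A_t$.

Second, $\Psi(t)\Psi(t')\leq C\Psi(t-t')$. Indeed, some translate of $A_{t'}$ meets $A_t$ in at least $c\rho^d\Psi(t)\Psi(t')$ points. Their differences satisfy $|v|\leq2\rho$ and $\dist(2(t-t')v,\Gamma)\leq4/\rho$.

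Third, $\Psi\to0$ uniformly on compact subsets of $(0,\infty)$. Otherwise $\Psi(t_\rho)\geq y>0$ along a sequence with $t_\rho\to t>0$. By the pigeonhole principle, each vector $v$ of a basis of $\Gamma^*$ has a multiple $lv\in A_{t_\rho}-A_{t_\rho}$ with $1\leq l\leq C/y$. In the limit, $2tlv\in\Gamma$ for some such $l$. This contradicts irrationality.

By the first two properties, two points where $\Psi^{1/2}\geq y$ are either within $C\rho^{-2}y^{-4/d}$ of each other or at least $cy^{4/d}$ apart. The set of such points in $[s,2s]$ thus has measure at most $C\rho^{-2}y^{-4/d}(1+sy^{-4/d})$. Integrating over $y\leq\gamma_s:=\sup_{[s,2s]}\Psi^{1/2}$, we get
\[\rho^2\int_s^{2s}\Psi^{1/2}\,\frac{\dd t}t\leq C\big(s^{-1}\gamma_s^{1-4/d}+\gamma_s^{1-8/d}\big).\]
For fixed $s$, this tends to zero by the third property. For $s\geq c/(2\rho)$, it is at most $C_Ts^{d/2-4}$ by the first. Since $d>8$, dominated convergence over dyadic $s\leq T$ proves \eqref{id:lattice}.

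Assertions (a) and (b) follow by subtracting \eqref{id:lattice} at two values of $\mu$. In (c), the two conditions give $|2\xi\cdot v+|v|^2|\leq2T$, which places $\xi/\rho$ in a slab of width $O(1/\rho)$. Hyperplanes have measure zero on $\mathbb S^{d-1}$, and those meeting $\{|\omega|\leq2\}$ form a compact family. So (c) follows from (b). \qed

\end{document}
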